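\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage,enumitem,hyperref}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cT}{\mathcal T}\newcommand{\fM}{\mathfrak M}
\newcommand{\bC}{\mathbb C}\newcommand{\bG}{\mathbb G}\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}\newcommand{\bT}{\mathbb T}\newcommand{\bZ}{\mathbb Z}
\newcommand{\wt}{\widetilde}\newcommand{\red}{\mathrm{red}}
\newcommand{\con}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\HH}{HH}
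\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ch}{ch}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\title[Arinkin transforms and singular moduli spaces]{Arinkin transforms over non-reduced curves and singular moduli spaces on Kuznetsov components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hartlieb and Shah identified the symmetric powers of the Kuznetsov component of a cubic fourfold with twisted derived categories of certain smooth Lagrangian fibered moduli spaces. We extend their theorem to all Mukai vectors of positive square. If the vector is not primitive, the moduli space is singular, and its derived category is replaced by the quasi-BPS category of P\u adurariu and Toda. First, we extend Arinkin's sheaf over non-reduced curves on K3 surfaces and show that it induces an equivalence onto the quasi-BPS category. We then deform this equivalence, which removes the assumption of a Lagrangian fibration for very general cubics and for very general members of every Hassett divisor.
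\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $S$ be a K3 surface. By \cite{BKR,Hai}, the derived category of the Hilbert scheme $S^{[n]}$ is the symmetric power $D^b(S)^{[n]}=D^b([S^n/\mathfrak S_n])$. Zhang \cite{Zha} proposed that every smooth $2n$-dimensional moduli space $M$ of stable objects in a K3 category $\cA$ satisfies
$$D^b(M,\theta^{\pm n})\simeq\cA^{[n]},$$
where $\theta$ is the obstruction to a universal object, and he proved this for $\cA=D^b(S)$. For the Kuznetsov component $\cA_Y$ of a cubic fourfold, the case of the Fano variety of lines is due to Kemboi and Segal \cite{KS}. Building on work of Bottini and Huybrechts \cite{BH}, Hartlieb and Shah obtained the following result in higher dimensions.

\begin{theorem}[{\cite[Thm.\ 1.8]{HS}}]\label{thm:HS}
Let $v$ be a primitive Mukai vector with $v^2=2n-2$ and let $\sigma\in\Stab^\dagger(\cA_Y)$ be $v$-generic. Suppose that $M=M_\sigma(\cA_Y,v)$ has Picard rank two and a rational Lagrangian fibration whose isotropic class has divisibility one. Then $D^b(M,\theta^n)\simeq\cA_Y^{[n]}$ for some $\theta\in\Br(M)$.
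\end{theorem}

The purpose of this note is to remove the primitivity of $v$, the condition on the divisibility and, for very general cubics, the Lagrangian fibration.

If $v=dv_0$ with $v_0$ primitive and $d>1$, the moduli space is singular. Apart from O'Grady's example, it has no crepant resolution \cite{KLS}. As a substitute, P\u adurariu and Toda \cite{PT2} introduced the (reduced) \emph{quasi-BPS categories} $\bT_w(\fM)\subset D^b(\fM)$, $w\in\bZ$, on the stack $\fM=\fM_\sigma(\cA,v)$ of semistable objects. For $d=1$, one has $\bT_w(\fM)=D^b(M,\theta^w)$. For $\cA=D^b(S)$ and $w$ prime to $d$, they conjectured that $\bT_w(\fM)$ is a deformation of $D^b(S^{[n]})$. As $d^2$ divides $n-1$, the weight $-n$ is always prime to $d$. We show that for this weight no deformation is needed.

\begin{theorem}[Thm.\ \ref{thm:cubic}]\label{thm:A}
Let $Y$ be a smooth cubic fourfold, let $v\in\wt H^{1,1}(\cA_Y,\bZ)$ be any vector with $v^2=2n-2>0$, and let $\sigma\in\Stab^\dagger(\cA_Y)$ be $v$-generic. Assume that
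\begin{enumerate}
\item $\rk H^{2,2}(Y,\bZ)=2$ and $v^\perp$ contains a non-zero isotropic algebraic class, or
\item $Y$ is very general, or very general in a Hassett divisor.
\end{enumerate}
Then there is an exact linear equivalence
$$\bT_{-n}(\fM_\sigma(\cA_Y,v))\simeq\cA_Y^{[n]}.$$
\end{theorem}

Case (i) contains Theorem \ref{thm:HS}, and case (ii) imposes no condition on $v$. We expect the conclusion to hold for every smooth cubic, but we do not prove this.

Theorem \ref{thm:HS} rests on Arinkin's autoduality \cite{Ari}, and its hypotheses ensure that only integral curves occur. For non-primitive $v$, non-reduced curves and strictly semistable sheaves cannot be avoided. Most of this note is devoted to the required duality.

\begin{theorem}[Thms.\ \ref{thm:CM} and \ref{thm:twisted}]\label{thm:B}
Let $S$ be a K3 surface with $\Pic(S)=\bZ H$ and let $\beta\in\Br(S)$. Let $\fM$ be the stack of semistable $\beta$-twisted sheaves with support in $|eH|$ and any fixed Euler characteristic. Let $w$ be prime to $e$ and put $X=\overline{\Pic}{}^w(\cC/|eH|)$. Then the Poincar\'e bundle extends to a twisted maximal Cohen--Macaulay sheaf on $X\times_{|eH|}\fM$, which induces an equivalence
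$$D^b(X,\gamma)\simeq\bT_w(\fM)$$
for a class $\gamma\in\Br(X)$.
\end{theorem}

For $\beta=1$, a duality of this kind is predicted by Toda \cite[Conj.\ 3.22, Sec.\ 4.3]{To2}. Arinkin's theorem was extended to fine compactified Jacobians of reduced curves in \cite{MRV}. For Higgs bundles of rank two, see also \cite{Li,To1}.

To treat a non-reduced curve $C$, we attach a smooth curve $\Gamma$ to it. Semistable sheaves on $C$ then extend to stable sheaves on $C+\Gamma$, whose moduli spaces are hyperk\"ahler manifolds. There we can apply Verbitsky's theory of hyperholomorphic sheaves, whose use for derived equivalences goes back to \cite{Mar,MSYZ}. We also use the intersection theorem in the manner of \cite{BM}, and we deform kernels in the spirit of \cite{HMS,AT}.

The note is organized as follows. Section \ref{sec:back} collects background material. In Section \ref{sec:CM}, we extend Arinkin's sheaf, and in Section \ref{sec:window} we show that it takes values in the quasi-BPS category. Section \ref{sec:FM} proves that it induces an equivalence. In Section \ref{sec:tw}, we add Brauer classes and pass to symmetric powers. Theorem \ref{thm:A} is proved in Section \ref{sec:cubic}.

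\subsection{Conventions}
We work over $\bC$. Categories and functors are dg-enhanced, and moduli stacks are classical. Universal objects have weight one for scalar automorphisms. We abbreviate maximal Cohen--Macaulay to MCM. The codepth of a module is the dimension of the local ring minus the depth of the module.

\section{Background}\label{sec:back}

\subsection{Quasi-BPS categories}
Let $\cA$ be the derived category of a twisted K3 surface or the Kuznetsov component of a cubic fourfold. Let $v=dv_0$ with $v_0$ primitive and $v^2=2n-2>0$, and let $\sigma$ be $v$-generic. The stack $\fM=\fM_\sigma(\cA,v)$ has a proper good moduli space $M$, see \cite{BLM}. For a polystable object $F=\bigoplus E_i\otimes V_i$, put $G=\Aut(F)$ and $R=\Ext^1(F,F)$. \'Etale locally on $M$, the stack is isomorphic to $[\mu^{-1}(0)/G]$, where $\mu$ is the moment map of $R$, see \cite{Dav}. We call this the \emph{chart} at $F$. The subscheme $\mu^{-1}(0)\subset R$ is a complete intersection of codimension $\dim G-1$, see \cite{KLS}.

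A cocharacter $\lambda$ of $G$ gives a grading $F=\bigoplus F_j$ with $v(F_j)=d_jv_0$. Let $\eta_\lambda$ be the sum of the positive $\lambda$-weights of $R$ and set
$$I_\lambda=\frac wd\sum_j jd_j+\Big[-\frac{\eta_\lambda}2,\frac{\eta_\lambda}2\Big].$$

\begin{definition}[\cite{PT2}]
An object of $D^b(\fM)$ satisfies the \emph{window condition} at $F$ if, for every $\lambda$, the derived fiber at $0$ of its direct image on $R$ has all its $\lambda$-weights in $I_\lambda$. The category $\bT_w(\fM)$ consists of the objects that satisfy this condition at every $F$.
\end{definition}

It suffices to test cocharacters with two weights, $0$ and $1$, since the end points of $I_\lambda$ are linear on Weyl chambers. The condition is independent of the chart: if it holds at $F'$, then in any chart it holds at each $\lambda$-fixed point with associated polystable object $F'$.

\begin{theorem}[P\u adurariu--Toda]\label{thm:PT}
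Let $w$ be prime to $d$.
\begin{enumerate}
\item The quasi-BPS category of a chart has a generator $\cT$, which remains one after affine \'etale base change on $\mu^{-1}(0)/\!/G$. The algebra $\Ext^*(\cT,\cT)$ is finite over $\bC[\mu^{-1}(0)]^G$.
\item The quasi-BPS category of the chart at $F=E^{\oplus d}$ is indecomposable.
\item If $\cA=D^b(S)$, then $\bT_w(\fM)$ is an $M$-linear semiorthogonal component of $D^b(\fM)$, compatibly with \'etale base change. It is smooth and proper, and its Serre functor is $[2n]$ \'etale locally on $M$.
\item Up to equivalence, $\bT_w(\fM)$ is independent of the generic $\sigma\in\Stab^\dagger(\cA)$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) only concern quivers, see \cite[Sec.\ 5]{PT1}. The Gorenstein hypothesis made there holds because the quotient has symplectic singularities \cite{KLS}. We take $\cT$ constant along $R^G$ and equivariant for the scaling of $R$. Parts (iii) and (iv) are in \cite[Thms.\ 1.1, 1.2]{PT2}, where (iv) is stated for untwisted K3 surfaces. Its proof compares two chambers with the stack on the wall between them, chart by chart. It uses only good moduli spaces and their quiver charts, and so applies to all $\cA$ above.

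\subsection{Sheaves on curves}
Until the end of Section \ref{sec:tw}, let $S$ be a K3 surface with $\Pic(S)=\bZ H$ and $H^2=2h$. Put $B=|eH|=\bP^n$, where $n=he^2+1$, and let $\cC\to B$ be the universal curve. Counting divisors $C_1+C_2$ and $2C_1+C_2$ shows that the non-integral curves have codimension $2h(e-1)-1$ for $e\ge2$. The non-reduced ones have codimension $3h$ for $e=2$ and at least $h(4e-5)-1$ for $e\ge3$. In particular,
\begin{equation}\label{eq:codim}
\operatorname{codim}\{\text{non-reduced curves}\}\ge2e\quad\text{unless }(e,h)=(2,1),\text{ where it equals }3.
\end{equation}

A pure one-dimensional sheaf $F$ with $c_1(F)=eH$ has a Fitting support in $B$. Its slope is $s(F)=\chi(F)/e$ and its degree is $\chi(F)+n-1$. Let $\fM^a$ be the stack of semistable sheaves of degree $a$. For $w$ prime to $e$, the stack $\fM^w$ is a $\bG_m$-gerbe, of class $\theta$, over a hyperk\"ahler manifold $X$ of K3$^{[n]}$-type. The Lagrangian fibration $\pi\colon X\to B$ is flat with $R^1\pi_*\cO_X\simeq\Omega_B$, see \cite{Mat}.

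The group scheme $J\to B$ of line bundles of multidegree zero acts on $X$. Its fiber $J_b$ is an extension of an abelian variety by an affine group. The abelian variety has dimension $g(b)$, the geometric genus of $(C_b)_\red$. Stabilizers have finite image in it, as one sees by taking determinants on the normalization. Recall also that $\dim\Sigma\le g(b)$ if $b$ is a general point of a subvariety $\Sigma\subset B$, see \cite{DS}.

Fix $C\in B$. Let $\wt e$ be a sufficiently large power of $2he$, and let $\Gamma\in|(\wt e-e)H|$ be smooth and transverse to $C_\red$. Objects attached to $\wt B=|\wt eH|$ carry a tilde, and we embed $B$ in $\wt B$ by adding $\Gamma$.

\begin{lemma}\label{lem:attach}
Let $E$ be stable and $F$ semistable, both with support $C$. There are line bundles $\ell,\ell'$ on $\Gamma$ such that every non-split extension $\wt E$ and a general extension $\wt F$ of the form
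$$0\to E\to\wt E\to\ell\to0,\qquad 0\to\ell'\to\wt F\to F\to0$$
are stable, with Euler characteristics prime to $2h\wt e$.
\end{lemma}
\begin{proof}
Choose the degrees so that $\chi(\wt E)\equiv\chi(\wt F)\equiv1$ modulo $2he$ and both $s(\wt E)-s(E)$ and $s(F)-s(\wt F)$ lie in $(0,e^{-2})$. Distinct slopes of sheaves on subcurves of $C$ differ by at least $e^{-2}$. In a destabilizing sequence, one of the outer terms is supported on $C$. So $\wt E$ can only be destabilized by a quotient onto which $E$ maps isomorphically, and then the extension splits.

Likewise, $\wt F$ is unstable only if its extension class vanishes on a stable subsheaf $F'\subset F$ of slope $s(F)$. These subsheaves form finitely many projective spaces of dimension less than $e$. Each of them imposes $c_1(F')\cdot\Gamma\ge e$ linear conditions.
\end{proof}

Thus $\wt E$ and $\wt F$ lie in fine moduli spaces $\wt X$ and $\wt X'$. Let $Z$ parametrize members of $\wt X'$ with a subsheaf $\ell''\in\Pic^{\deg\ell'}(\Gamma)$ and semistable quotient. Up to scalars, $Z$ is open in a vector bundle of extensions, so it is smooth over $\fM^a$, where $a=\deg F$. Its fiber over $b\in B$ has dimension $\dim\fM^a_b+\wt n-n+1$ and injects into a fiber of $\wt X'\to\wt B$. Hence $\dim\fM^a_b\le n-1$. As $\fM^a$ is a local complete intersection of dimension $2n-1$, it is flat over $B$.

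\subsection{Arinkin's sheaf}
The relative Hilbert scheme $\cC^{[m]}\subset S^{[m]}\times B$ is a flat local complete intersection over $B$. The maps $\xi\mapsto I_{\xi/C}^\vee(-jH)$ with $j\gg0$ give smooth charts around every sheaf that is generically invertible on its support. So the stack $\mathfrak C$ of sheaves that are semistable or generically invertible is also a flat local complete intersection over $B$. Line bundles are dense in its fibers over reduced curves, see \cite{MRV}.

If $E$ or $F$ is a line bundle on $C$, put
$$\cP(E,F)=\det R\Gamma(E\otimes F)\otimes\det R\Gamma(E)^{-1}\otimes\det R\Gamma(F)^{-1}\otimes\det R\Gamma(\cO_C).$$
Let $\cP$ be the reflexive extension to the normal stack $\mathfrak C\times_B\mathfrak C$. It is symmetric and has weight $\deg E$ in $F$. For line bundles $N$, the identities
\begin{equation}\label{eq:square}
\cP(E,F\otimes N)\simeq\cP(E,F)\otimes\cP(E,N),\qquad\cP(E,F^\vee)\simeq\cP(E,F)^\vee
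\end{equation}
hold in families, since they hold outside codimension two.

Let $S^{[m]}\xleftarrow{\psi}I_m\xrightarrow{\phi}S^m$ be the isospectral Hilbert scheme. We identify $D^b(S)^{[m]}$ with $D^b(S^{[m]})$ by the equivalence $(\psi_*L\phi^*(-))^{\rm sgn}\otimes\det(\cO^{[m]})^{-1}$. Let $Q$ be the image of $\cF^{\boxtimes m}$, where $\cF$ is the universal sheaf on $S\times\mathfrak C$.

\begin{lemma}[Arinkin]\label{lem:ari}
The object $Q$ is the sheaf $\cP(I_{\xi/C}^\vee,F)$ on $\cC^{[m]}\times_B\mathfrak C$. In particular, $\cP(I_q^\vee,F)=F|_q$. Wherever $E$ is generically invertible, $\cP$ is MCM and flat over the second factor.
\end{lemma}
\begin{proof}
We recall the argument of \cite[Secs.\ 4, 5]{Ari}. The sheaf $F^{\boxtimes m}$ has a locally free resolution of length $m$. By \cite{Hai}, $\psi$ is finite and flat, and $\phi^{-1}(C^m)$ has codimension $m$. So $Q$ is flat over $\mathfrak C$ with Cohen--Macaulay fibers of codimension $m$. Its support can therefore be computed over smooth curves, where it is $\cC^{[m]}$. If $\xi$ lies in the smooth locus of a reduced curve, then $Q=\det(F|_\xi)\otimes\det(\cO_\xi)^{-1}=\cP$. The remaining locus has codimension at least two.
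\end{proof}

We will use the following consequence of local duality.

\begin{lemma}\label{lem:depth}
Let $P$ be a reflexive module over a Gorenstein local ring of dimension $c$, MCM on the punctured spectrum. If $\depth P+\depth P^\vee\ge c+2$, then $P$ is MCM.
\end{lemma}
\begin{proof}
For $2\le i<c$, the module $H^i_{\mathfrak m}(P)$ is Matlis dual to $H^{c+1-i}_{\mathfrak m}(P^\vee)$.
\end{proof}

\section{Extending Arinkin's sheaf}\label{sec:CM}
The goal of this section and the next is the following theorem. Here we prove it for $(e,h)\ne(2,1)$.

\begin{theorem}\label{thm:CM}
If $w$ is prime to $e$, then $\cP$ is MCM on $\fM^w\times_B\fM^a$ for every $a$.
\end{theorem}

We argue by induction on $\nu(C)=(C-C_\red)\cdot H$, for all $e$ at once. The case $\nu=0$ is Lemma \ref{lem:ari}. So let $(E,F)$ be a point over a non-reduced curve $C$, and choose $\Gamma$, $\ell$ and a general $\wt F$ as in Lemma \ref{lem:attach}. We first study $\wt\cP$ on $\wt X\times_{\wt B}\wt X'$.

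\begin{lemma}\label{lem:flat}
The sheaves $\wt\cP$ and $\wt\cP^\vee$ are flat over $\wt X$ near the fiber over $C+\Gamma$.
\end{lemma}
\begin{proof}
By \eqref{eq:square}, it suffices to treat $\wt\cP$. Let $L$ be ample on $\wt X'$ and put $V=\pr_{1*}(\wt\cP\otimes L^k)$ with $k\gg0$. A superscript $\circ$ denotes the part over integral curves, whose complement has codimension at least four. The sheaf $V$ is the direct image of a vector bundle on $\wt X^\circ$, hence reflexive. Arinkin's equivalence \cite{Ari} gives
$$H^2(\wt X^\circ,\mathcal End\,V)=H^2(\wt X'^\circ,\cO)=\bC=H^2(\wt X^\circ,\cO).$$
So the contraction of the Atiyah class of $V$ with any $\tau\in H^1(\wt X,T_{\wt X})$ is scalar on $\wt X^\circ$. For a direct summand $V'$ of $\mathcal End\,V$, the corresponding contraction vanishes there. Therefore
$$\tau\con\ch_2(V')=0\quad\text{in }H^3(\wt X,\Omega^1)\subset H^3(\wt X^\circ,\Omega^1).$$
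For each K\"ahler class, the associated algebra $\mathfrak{su}(2)_\bC$ is generated by one such contraction and its conjugate. Thus $\ch_2(V')$ is $SU(2)$-invariant.

On a smooth fiber, $V$ is the Fourier transform of an ample line bundle. It is simple and becomes a sum of copies of a line bundle after an isogeny, so it is slope stable. Let $q$ be the Beauville--Bogomolov form and $f=\pi^*\cO(1)$. For $V_1\subset V$ of smaller positive rank, put $\delta=c_1(V_1)/\rk V_1-c_1(V)/\rk V$. By Fujiki's relation, stability on the fibers gives $q(\delta,f)<0$, hence $q(\delta,f)\le-(\rk V)^{-2}$. For $\omega$ in a small open set of K\"ahler classes, $q(\delta,\omega)$ is uniformly bounded above. So $V$ is stable for the open set of classes $cf+\omega$, where $c\gg0$. By \cite{BS}, $\mathcal End\,V$ is polystable for all these classes, and its stable summands have $c_1=0$.

The singular locus of a stable reflexive sheaf with $SU(2)$-invariant $c_1$ and $c_2$ is trianalytic \cite[Claim 3.16, Thm.\ 3.19]{Ve2}. Here this holds for an open set of K\"ahler classes, so the locus is absolutely trianalytic. On a manifold of K3$^{[n]}$-type, such a proper subset is finite \cite{Ve1}, see also \cite{SV}. Hence $\mathcal End\,V$ is locally free outside a finite set, and so is $V$ by \cite[Thm.\ 4.4]{AG}.

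The sheaf $\wt\cP$ is flat over every point at which $V$ is free for all $k\gg0$. The closed set of points of $\wt X$ over which it is not flat is thus countable, hence finite. By \eqref{eq:square}, it is invariant under $\wt J$. It misses the fiber over $C+\Gamma$, where all orbits have positive dimension.
\end{proof}

\begin{lemma}\label{lem:big}
The sheaf $\wt\cP$ is MCM at $(\wt E,\wt F)$ for every $\wt E\in\wt X$ with support $C+\Gamma$.
\end{lemma}
\begin{proof}
Otherwise, let $\cN$ be a component of the non-MCM locus through this point and $\Sigma\subset\wt B$ its image. The function $\nu$ is upper semicontinuous, so by induction it is constant on $\Sigma$ near $C+\Gamma$. Consequently, the curves $(C_b)_\red$, $b\in\Sigma$, converge to $(C+\Gamma)_\red$.

The curve $\Gamma$ meets the multiple components of $C$ in $r\ge\Gamma\cdot H$ points. These nodes of the reduced curve persist along $\Sigma$, because their two branches have different multiplicities. Regluing the trivial bundle at these points defines a family of homomorphisms from $\bG_m^r$ to the affine part of $\wt J_b$. At $\wt F$, this torus rescales $r$ non-zero components of the extension class. Its orbit has dimension at least $r-\dim\Aut(F)\ge2$, and the same holds nearby. So at a general point of $\cN$, the $\wt J$-orbit of the second sheaf has dimension at least $g(b)+2\ge\dim\Sigma+2$.

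Let $c$ be the codimension of $\cN$ and $c'\ge\wt n-\dim\Sigma$ the codimension of its image in $\wt X$. Since $\cN$ is invariant under $\wt J$ acting on the second factor,
$$c\le c'+\wt n-\dim\Sigma-2\le2c'-2.$$
By Lemma \ref{lem:flat}, $\wt\cP$ and $\wt\cP^\vee$ have depth at least $c'$ at the generic point of $\cN$. This contradicts Lemma \ref{lem:depth}.
\end{proof}

It remains to detach $\Gamma$. Put $X'=\wt X'\times_{\wt B}B$. This is a reduced local complete intersection in which line bundles are dense. The sheaf $\ell'$ is the maximal subsheaf of $\wt F$ supported on $\Gamma$, and $\Hom(\ell',F)=0$. By properness of the Quot scheme, $Z\to X'$ is therefore a closed embedding near $\wt F$. Its image is the union of the components whose general member $N$, a line bundle on $C_b+\Gamma$, satisfies $\deg N|_{C_b}=a$.

Let $\cG$ be the pullback of $\wt\cP$ to $\fM^w\times_BX'$ along $E\mapsto E\oplus\ell$, where this is defined. Write $\cG=\bigoplus\cG_i$, where the scalars of $E$ act on $\cG_i$ with weight $a+i$. The next lemma holds on the stable locus of $\fM^w$ for every $w$.

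\begin{lemma}\label{lem:piece}
Near $\wt F$, consider the locus where $\wt\cP$ is MCM and flat over the first factor at $E\oplus\ell$. It contains the part over reduced curves. On this locus, every $\cG_i$ is MCM, and $\cG_0$ is the pullback of $\cP$ to $\fM^w\times_BZ$, up to a line bundle.
\end{lemma}
\begin{proof}
By flatness, $\cG$ is MCM, and so are its summands. At a line bundle $N$, the weight is $\chi(E\otimes N)-\chi(E)=\deg N|_{C_b}$. So $\cG_0$ is reflexive of rank one on $\fM^w\times_BZ$. If $N\in Z$ is a line bundle with quotient $F$, then $E\otimes N=E\otimes F$ and $N|_\Gamma=\ell''(C_b)$. The defining formula shows that $\cG_0$ and $\cP$ differ there by a line bundle defined on all of $Z$.

The complement of the line bundles in $Z$ has only one divisorial component. On it, the extension class vanishes at one point of $C_b\cap\Gamma$; these points are permuted transitively by monodromy. This prime divisor is Cartier, being cut out by the determinant of the map $H^0(\cO_{C_b\cap\Gamma})\to\Ext^1(F,\ell'')$ given by the extension class. Its preimage in $\fM^w\times_BZ$ is prime too, and the claim follows.
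\end{proof}

\begin{lemma}\label{lem:codepth}
The sheaf $\cP$ has codepth at most $e-1$ at $(E,F)$.
\end{lemma}
\begin{proof}
Choose $p\in C\cap\Gamma$ and let $m\le e$ be the multiplicity of $C$ at $p$. Let $D\subset\Gamma$ be a small disc around $p$, with complement $D'$. Replace $X$ and $X'$ by small analytic neighborhoods of $E$ and $\wt F$. The classes in $\Ext^1(\ell,E)$ supported in $D$ form a trivial bundle $W$ of rank $m$ on $X$. The universal extension of $\ell$ by $E\otimes\cO(1)$ defines a map $\bP(W)\to\wt X$. By Lemmas \ref{lem:flat} and \ref{lem:big}, the pullback of $\wt\cP$ to $\bP(W)\times_BX'$ is MCM. Let $\cQ$ be its twist by $\cO(-a-m)$.

\emph{Step 1: Labelling the components of $X'$.}
Trivialize the universal sheaf topologically on $\partial D\times X'$. This splits degrees on $\Gamma$ as $\deg_D+\deg_{D'}$. For a line bundle $N\in X'$, let $N_\Gamma=N|_\Gamma(-C_b)$ be its maximal subsheaf on $\Gamma$, and put
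$$i=\deg_D\ell'-\deg_DN_\Gamma,\qquad i'=\deg_{D'}\ell'-\deg_{D'}N_\Gamma.$$
These numbers are constant on each component of $X'$, and $\deg N|_{C_b}=a+i+i'$.

Let $N$ tend to $\wt F$. The limit of $N_\Gamma$ is contained in $\ell'$, so $i,i'\ge0$. The limit of $N|_\Gamma$ surjects onto $\wt F|_\Gamma/\text{torsion}$. The latter is strictly larger than $\ell'$ at $p$, since the extension does not split there. Hence $\deg_DN_\Gamma+m>\deg_D\ell'$, that is, $i\le m-1$.

\emph{Step 2: The components with $i'=0$ support a direct summand $\cQ_0$ of $\cQ$.}
Since $\mathcal End\,\cQ$ satisfies $S_2$, it suffices to check that the corresponding idempotent is regular in codimension one. At a general point of a divisor along which $i'$ jumps, the curve is nodal and the sheaf fails to be invertible at a single node $q_0\in D'$. There $(q,N)\mapsto I_q^\vee\otimes N$ is a smooth chart of $X'$. In this chart, $\cQ$ is $\wt E|_q$ up to a line bundle, by Lemma \ref{lem:ari} and \eqref{eq:square}. But the universal extension splits near $q_0$. So $\cQ$ splits along the two branches, as required.

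\emph{Step 3: The direct image over reduced curves.}
Let $\rho$ be the projection to $X\times_BX'$ and put $\cK=R\rho_*\cQ_0[m-1]$. Over reduced curves, $\wt\cP$ is also flat at the split extension. Its pullback to $W\times_BX'$ is thus a graded module on which the coordinates $z_1,\dots,z_m$ of $W$ form a regular sequence with quotient $\cG$. Filtering by the degree of generators gives the subquotients $\cG_j[z_1,\dots,z_m]$. So $\cQ$ is filtered by the sheaves $\cG_j\boxtimes\cO(j-m)$, supported on the components with $i+i'=j$.

By Step 1, the induced filtration of $\cQ_0$ involves all of $\cG_0$, and otherwise only indices $1\le j\le m-1$. The latter have no cohomology on $\bP^{m-1}$. Hence $\cK\simeq\cG_0$ over reduced curves.

\emph{Step 4: Depth.}
Work over the local ring at $(E,\wt F)$. The complex $\cK$ lies in degrees $\le0$. Since $\cQ_0$ is MCM, the \v Cech complex shows that
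$$\depth\cK_{\mathfrak p}\ge\operatorname{ht}\mathfrak p-m+1$$
for every prime $\mathfrak p$. Over non-reduced curves, this is at least $2$ by \eqref{eq:codim}. If the lowest cohomology module of $\cK$ had negative degree, the depth would be negative at a generic point of its support. So $\cK$ is a module. Having depth at least $2$ over non-reduced curves, it is the reflexive extension of $\cG_0$. By Lemma \ref{lem:piece}, this is the pullback of $\cP$ along a smooth map. Its codepth is at most $m-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CM} for $(e,h)\ne(2,1)$]
By Lemma \ref{lem:codepth} and \eqref{eq:square}, both $\cP$ and $\cP^\vee$ have codepth at most $e-1$ near $(E,F)$. A component of the non-MCM locus would have codimension $c\ge2e$, by Lemma \ref{lem:ari} and \eqref{eq:codim}. As $2(c-e+1)\ge c+2$, Lemma \ref{lem:depth} rules this out.
\end{proof}

\section{The window condition}\label{sec:window}
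In this section, we bound the weights of $\cP$ and finish the proof of Theorem \ref{thm:CM}. Let $w$ be prime to $e$, write $\fM=\fM^a$, and let $\Phi\colon D^b(X,\theta^{-a})\to D^b(\fM)$ be the functor with kernel $\cP$.

\begin{proposition}\label{prop:window}
If $\cP$ is MCM, then $\Phi$ takes values in $\bT_w(\fM)$.
\end{proposition}
\begin{proof}
In the chart at $F$, let $\lambda$ act on $F=F_1\oplus F_2$ with weights $1$ and $0$, where $F_j$ has support $C_j\in|e_jH|$. Push $\cP$ forward to $X\times R$ and take its derived restriction to $X\times R^\lambda$. Let $\cK$ be the summand with weights outside $I_\lambda$. We must show that $\cK$ vanishes along $X\times\{0\}$.

Suppose first that $C=C_1+C_2$ is reduced. Then $G$ is a torus, so the equations of $\mu^{-1}(0)$ have weight zero. By Lemma \ref{lem:ari}, $\cP$ is flat over $\fM$ with MCM fibers. Hence every weight already occurs at a line bundle $E$, where it equals $\deg E|_{C_1}$. Stability of $E$, tested on the quotient $E|_{C_1}$ and the subsheaf $E|_{C_1}(-C_2)$, gives the required inequality
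$$\Big|\deg E|_{C_1}-\frac{e_1}ew\Big|<\frac{C_1\cdot C_2}2=\frac{\eta_\lambda}2.$$

In general, take a counterexample with $\dim G$ minimal. On $X\times R$, the sheaf $\cP$ has projective dimension $n+\dim G-1$. By the intersection theorem \cite{BM}, each component of the support of $\cK$ has at most this codimension. Take one that meets $X\times\{0\}$. Since the fibers of $\pi$ have codimension $n$, its image $\cN\subset R^\lambda$ satisfies
\begin{equation}\label{eq:N}
\operatorname{codim}(\cN\subset R^\lambda)\le\dim G-1.
\end{equation}
Write $F=\bigoplus E_i\otimes V_i$, and let $a_i,b_i$ be the dimensions of the two weight spaces of $V_i$. Call $i$ \emph{mixed} if $a_ib_i\ne0$, and \emph{pure} otherwise.

If no index is mixed, then $R^\lambda\cap\mu^{-1}(0)$ has codimension $\dim G-2$ in $R^\lambda$. It is the product of the charts at $F_1$ and $F_2$, so it is flat over $|e_1H|\times|e_2H|$. The pairs with non-reduced sum have codimension at least two. By \eqref{eq:N}, $\cN$ contains a point over a reduced curve, which we have excluded.

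Now suppose that some index is mixed. By minimality, the polystable objects attached to points of $\cN$ have automorphism group $G$. So $\cN\subset R^G\times\cN_0$, where $\cN_0$ is the null cone of the centralizer $G^\lambda$ in $R^\lambda\cap\mu^{-1}(0)$. This cone lies in the symplectic complement of $R^{G^\lambda}$. It is isotropic: by the Hilbert--Mumford criterion, it is swept out from isotropic subspaces by orbits, and these are null directions in $\mu^{-1}(0)$.

Put $2p_i=\dim\Ext^1(E_i,E_i)\ge4$ and $x_{ij}=\dim\Ext^1(E_i,E_j)\ge2$. The codimension of $\cN$ is at least $\frac12(\dim R^\lambda+\dim R^{G^\lambda})-\dim R^G$, which equals
$$\sum_{\rm mixed}p_i(a_i^2+b_i^2)+\sum_{\rm pure}p_i(a_i^2+b_i^2-1)+\sum_{i<j}x_{ij}(a_ia_j+b_ib_j).$$
Each pure index contributes at least $2$ to the last sum, through its pairing with a mixed one. So the total is at least $\sum(a_i+b_i)^2=\dim G$, contradicting \eqref{eq:N}.
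\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CM} for $(e,h)=(2,1)$]
Lemma \ref{lem:codepth} still applies. By Lemma \ref{lem:depth}, it remains to treat points of codimension three, that is, general points $(E,F)$ of components of the fiber over $2C_0$, with $C_0$ smooth. If $F$ is generically invertible, we use Lemma \ref{lem:ari}. Otherwise, $F$ is a general semistable bundle of rank two on $C_0$, hence stable.

We apply Lemma \ref{lem:piece} with the roles of $E$ and $F$ exchanged and with $s(\ell)=s(F)$. Then $F\oplus\ell$ is polystable, and $\wt\cP$ is MCM there by the case already proved. We have to show that it is flat over the stack at $F\oplus\ell$. Equivalently, the direct images $V$ of its sufficiently ample twists must be locally free there.

These sheaves are MCM, and they satisfy the window condition by Proposition \ref{prop:window}. Up to a smooth factor, the chart is the quadric $\sum_{j=1}^kx_jy_j=0$ with weights $\pm1$, where $k=C\cdot\Gamma$. The interval $I_\lambda$ has length $k$ and non-integral end points. By Kn\"orrer periodicity, a non-free graded MCM module on the quadric has a summand given by the Koszul factorization, which involves $k+1$ consecutive weights. So $V$ is free.
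\end{proof}

\section{The Fourier--Mukai transform}\label{sec:FM}
We now prove the untwisted case of Theorem \ref{thm:B}. Write $\bT=\bT_w(\fM)$.

\begin{theorem}\label{thm:equiv}
The functor $\Phi\colon D^b(X,\theta^{-a})\to\bT$ is an equivalence.
\end{theorem}

This is known over an open set $B^\circ\subset B$ whose complement has codimension at least three. For $(e,h)\ne(2,1)$, take the integral curves and apply \cite{Ari}. For $(e,h)=(2,1)$, take the reduced curves. Locally over them, a generic perturbation of the polarization defines a fine compactified Jacobian. Restriction identifies $\bT$ with its twisted derived category, by the magic window theorem \cite[Sec.\ 3.3]{HL}. Then $\Phi$ becomes the equivalence of \cite{MRV}.

\begin{lemma}\label{lem:serre}
The Serre functor of $\bT$ satisfies $\mathsf S\Phi\simeq\Phi[2n]$. In particular, the right adjoint $\Phi^*$ of $\Phi$ is also a left adjoint.
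\end{lemma}
\begin{proof}
The functor $\Phi$ sends sufficiently ample twists of a vector bundle to reflexive sheaves. By Theorem \ref{thm:PT}(iii), so does $\mathsf S\Phi[-2n]$. Its kernel is therefore a sheaf, equal to the direct image of its restriction over $B^\circ$. There it agrees with $\cP$, since equivalences commute with relative Serre functors.
\end{proof}

Let $\Psi$ be the kernel of $\Phi^*\Phi$ on $X\times X$. It is the direct image of a complex on $X\times_BX$. Let $\varpi$ be the symplectic form of $X$. Subscripts $1$ and $2$ denote pullback from the two factors.

\begin{lemma}\label{lem:iso}
The complex $\Psi$ is a Cohen--Macaulay sheaf of dimension $2n$, and its support is isotropic for $\varpi_1-\varpi_2$.
\end{lemma}
\begin{proof}
The Lie algebra of $J$ is $\Omega_B$. Put $B'=\Spec_B(\cO_B\oplus T_B)$. As $H^2(B,T_B)=0$, there is a tautological first order deformation $N$ of the trivial bundle on $\cC\times_BB'$. The line bundle $\cP(-,N)$ defines a class $\kappa\in H^1(X,\pi^*T_B)$. It induces a non-zero map $\Omega_B\to R^1\pi_*\cO_X\simeq\Omega_B$, which must be an isomorphism. Hence its contraction with a generator of $H^1(B,\Omega_B)$ is a non-zero multiple of $\bar\varpi\in H^2(X,\cO_X)$.

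Tensoring with $N$ is an automorphism of $\fM\times_BB'$. By \eqref{eq:square}, the pullback of $\Psi$ to $X\times_BX\times_BB'$ is therefore unchanged when twisted by the line bundle of class $\kappa_1-\kappa_2$. Let $\Sigma$ be a resolution of a component of the support of $\Psi$. Pull back a cohomology sheaf that has positive rank on $\Sigma$ and take determinants. This gives $\kappa_1=\kappa_2$ on $\Sigma$. So $\bar\varpi_1=\bar\varpi_2$ in $H^2(\Sigma,\cO)$, and $\varpi_1=\varpi_2$ on $\Sigma$ by Hodge symmetry.

Thus the support of $\Psi$ has codimension at least $2n$. Being MCM, $\cP$ is flat over $X$, and the derived fibers of $\Psi$ are the groups $\Ext^{*+2n}(\cP_{E'},\cP_E)$ between sheaves. By Lemma \ref{lem:serre}, they lie in degrees $[-2n,0]$. The acyclicity lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
\emph{Full faithfulness.} The cycle of $\Psi$ is $\Delta+\mathcal Z$, where $\mathcal Z$ is effective and lies over $B\setminus B^\circ$. We show that $\mathcal Z=0$.

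Choose $\tau\in H^1(X,T_X)$ such that $\omega=\tau\con\varpi$ is an ample class. View $\tau$ as a natural transformation $\mathrm{id}\to[2]$. Using both adjunctions, define
$$\zeta\colon\mathrm{id}_\bT\to\Phi\Phi^*\xrightarrow{\Phi\tau\Phi^*}\Phi\Phi^*[2]\to\mathrm{id}_\bT[2].$$
After rescaling $\zeta$, we have $\zeta\Phi=\Phi\tau$ over $B^\circ$. Now $\Ext^2(\Phi,\Phi)=H^2(X,\Delta^!\Psi)$, and $\Delta^!\Psi$ is locally a complex of vector bundles in degrees $\ge0$. Removing a subset of codimension three is thus injective on this group. So $\zeta\Phi=\Phi\tau$ holds globally. Passing to adjoints gives $\Phi^*\zeta=\tau\Phi^*$, and hence $\tau\Psi=\Psi\tau$.

In other words, the contraction of the Atiyah class of $\Psi$ with $\tau_1+\tau_2$ vanishes. By \cite[Cor.\ 4.3]{BF}, so does the contraction of its cycle class. The same is true for $\cO_\Delta$, so $(\tau_1+\tau_2)\con[\mathcal Z]=0$. Lemma \ref{lem:iso} gives $(\varpi_1-\varpi_2)[\mathcal Z]=0$. Contracting this identity yields $\omega_1[\mathcal Z]=\omega_2[\mathcal Z]$. Since $\mathcal Z$ does not dominate $X$,
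$$(\omega_1+\omega_2)^{2n}[\mathcal Z]=2^{2n}\omega_1^{2n}[\mathcal Z]=0.$$
Thus $\mathcal Z=0$, and $\Psi$ is a line bundle on $\Delta$. The unit $\cO_\Delta\to\Psi$ is invertible over $B^\circ$, hence everywhere.

\emph{Essential surjectivity.} By Lemma \ref{lem:serre}, we have an orthogonal decomposition $\bT=\bS\oplus\bS'$, where $\bS$ is the image of $\Phi$ and $\bS'$ is supported over $B\setminus B^\circ$. The category $\bS$ is the only indecomposable summand with full support. So it is preserved by line bundles on the projective variety $M$, and the decomposition is $M$-linear.

In each chart, the projection to $\bS'$ gives a central idempotent $\epsilon$ of $\Ext^*(\cT,\cT)$ over an \'etale neighborhood of the origin. Along $R^G$, this algebra is a trivial bundle, so $\epsilon$ has locally constant rank. Hence the support of $\bS'$ is a closed union of strata of $M$, for the stratification by polystable type. The closure of each stratum contains the points $E^{\oplus d}$, by the irreducibility of the moduli spaces \cite{KLS}.

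So if $\bS'\ne0$, then $\epsilon\ne0,1$ in the completion at such a point. The center of $\Ext^*(\cT,\cT)$ is a finite graded algebra over a positively graded ring, so the idempotents of its completion are homogeneous. Thus $\epsilon$ decomposes the category of the whole chart, contradicting Theorem \ref{thm:PT}(ii).
\end{proof}

\section{Brauer classes and symmetric powers}\label{sec:tw}
In this section, we twist the equivalence and compare it with a functor that exists for every K3 category. Let $\beta\in\Br(S)$, and let $\fM$ be a stack of semistable $\beta$-twisted sheaves with support in $B$ and fixed Mukai vector.

\begin{theorem}\label{thm:twisted}
For $w$ prime to $e$, the Poincar\'e sheaf induces an equivalence $\Phi\colon D^b(X,\gamma)\simeq\bT_w(\fM)$ for some $\gamma\in\Br(X)$.
\end{theorem}
\begin{proof}
We glue as in \cite[Secs.\ 3, 4]{HS}. On an \'etale cover $\{B_i\}$ of $B$, there are $\beta$-twisted line bundles $N_i$ on $\cC\times_BB_i$. Modulo $\bZ$, their rational degrees on components of fibers are given by pairing with a B-field. After refining the cover and twisting by line bundles, we may assume that these degrees are a fixed multiple of the $H$-degree. Then $F\mapsto F\otimes N_i^{-1}$ identifies $\fM$ with some $\fM^a$ over $B_i$.

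By \eqref{eq:square}, the sheaves $\cP(E,F\otimes N_i^{-1})$ differ by the line bundles $\cP(E,N_j\otimes N_i^{-1})$, which descend to $X$. By bilinearity of the Deligne pairing, these define a gerbe on $X$. The local sheaves thus glue to a twisted kernel. The window condition and the invertibility of the unit and counit are \'etale local on $B$, so Theorem \ref{thm:equiv} applies.
\end{proof}

Put $\cD=D^b(S,\beta)^{[n]}$, which we identify with $D^b(S^{[n]},\beta^{[n]})$ by \cite[Prop.\ 1.2]{BH}. The universal object defines a functor
$$\mathsf E\colon\bT_{-n}(\fM)\to\cD,\qquad\cG\mapsto R\pr_*(\cG\otimes\cF^{\boxtimes n}).$$
We represent Brauer classes by $\mu_r$-gerbes. Then $\HH_j(\cD)=\bigoplus_{p-q=j}H^{p,q}(S^{[n]})$, and functors act through the Mukai vectors of their kernels. Set $\HH_{\rm top}=\HH_{2n}\oplus\HH_{2n-2}$. This space is spanned by $\varpi^n$, $\varpi^{n-1}$, $\varpi^{n-1}H^{1,1}$ and $\varpi^n\bar\varpi$.

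\begin{proposition}\label{prop:seed}
There is an equivalence $\Theta\colon\cD\to\bT_{-n}(\fM)$ such that $\mathsf E\Theta$ is the identity on $\HH_{\rm top}(\cD)$.
\end{proposition}
\begin{proof}
Take $w=-n$, which is prime to $e$. Let $U\subset S^{[n]}$ consist of the subschemes $\xi$ lying on a unique curve $C\in B$. Its complement $\Sigma$ has codimension at least two, as $\cC^{[n]}$ is irreducible. For $\xi\in U$, the sheaf $I_{\xi/C}^\vee$ has $\chi=h^0=1$ and is generically generated by its section, so it is stable. Hence $\xi\mapsto I_{\xi/C}$ embeds $U$ in $X$ and defines a birational map $f\colon S^{[n]}\dashrightarrow X$. Its action on $H^2$ induces an isomorphism $f_*$ on $\HH_{\rm top}$, which is also the action of the closure of its graph.

By Lemma \ref{lem:ari}, the kernel of $\mathsf E$ over $U$ is $\cP^\vee$. So $\gamma$ and $\beta^{[n]}$ agree on $U$. Moreover, $\mathsf E$ agrees over $U$ with $\Phi^{-1}$, up to a shift and a line bundle, which we absorb into $\Phi$. The Mukai vector of $\mathsf E\Phi$ is then the graph of $f^{-1}$ plus a cycle supported on $X\times\Sigma$.

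This cycle acts by zero on $\HH_{\rm top}$. Indeed, its image has Hodge types $(p,q)$ with $p,q\ge2$, so only $\varpi^n\bar\varpi$ could occur. Pairing with $\bar\varpi^{n-1}$, we see that it is enough to show that $\varpi^{n-1}$ vanishes on each component of $\Sigma$ of codimension two. Over such a component lies a divisor of $\cC^{[n]}$, which is contracted in both $S^{[n]}$ and $X$. The fibers of the first contraction embed in $B$, while those of the second map to points of $B$. Both are null for $\varpi$. So $\varpi$ has rank less than $2n-2$ on this divisor, as claimed. Thus $\mathsf E\Phi$ acts as $f_*^{-1}$.

By \cite[Thm.\ 0.3]{MSYZ}, there is an equivalence $\Xi\colon\cD\to D^b(X,\gamma)$. It is a composite of functors $\Phi_{\mathcal E_2}\Phi_{\mathcal E_1}^{-1}$, where $\mathcal E_j$ is a twisted bundle on $X_0\times X_j$ and $X_1,X_2$ are birational models \cite[Sec.\ 1]{MSYZ}. The two bundles are deformations of each other. Parallel transport along this deformation is the identity on $H^2(X_0)$, and it is the birational identification $H^2(X_1)\simeq H^2(X_2)$. Mukai vectors are flat and parallel transport is multiplicative, so $\Xi$ acts on $\HH_{\rm top}$ as $f_*$. Changing the $\mu_r$-gerbes compatibly on both sides conjugates by the exponential of a rational divisor class, which commutes with $f_*$. We put $\Theta=\Phi\Xi$.
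\end{proof}

\begin{remark}\label{rem:general}
For given $(e,h)$, the induction in Section \ref{sec:CM} involves only finitely many linear systems. We used $\Pic(S)=\bZ H$ only to know that the components of their members are multiples of $H$. So all results above hold whenever $H$ is ample and every integral curve of degree at most some constant $c(e,h)$ has class in $\bZ H$.
\end{remark}

\section{Moduli spaces on Kuznetsov components}\label{sec:cubic}
To prove Theorem \ref{thm:A}, we deform $\Theta$ in directions in which the fibration disappears. The functor $\mathsf E$ survives the deformation and serves to match the periods of the two sides.

Consider a family of cubic fourfolds over a smooth connected curve $T$, with Kuznetsov components $\cA_t$, a constant class $v$ and a relative stability condition. The relative stack $\fM\to T$ has a proper good moduli space \cite[Thm.\ 21.24]{BLM}.

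\begin{proposition}\label{prop:deform}
Suppose that the stability condition is $v$-generic at $0\in T$ and at very general points, and that $(\cA_0,\fM_0)$ is as in Proposition \ref{prop:seed}. Then $\bT_{-n}(\fM_t)\simeq\cA_t^{[n]}$ for all but countably many $t$.
\end{proposition}
\begin{proof}
Put $A=\widehat\cO_{T,0}=\bC[[t]]$ and $A_k=A/t^{k+1}$, and let $K$ be an algebraic closure of $\bC((t))$. The family is defined over a countable field. So all but countably many fibers are isomorphic to the fiber over $K$ through a field isomorphism, and it suffices to treat that fiber. We base change to $A$.

The stable factors of a polystable object of $\fM_0$ deform over $A$ by \cite[Sec.\ 31]{BLM}. Their Ext-algebra is constant, being determined by the Serre pairing. It is formal over $K$ by \cite{Dav}, hence over $A$ by Kaledin's theorem \cite{Lun}. So \'etale locally on $M$, the stack $\fM$ is the product of a chart with $\Spec A$.

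\emph{Step 1: Two deformations.}
Put $\cD=\cA^{[n]}$ and $\bT_0=\bT_{-n}(\fM_0)$. Let $\bT\subset D^b(\fM)$ be the thick subcategory generated by $i_*\bT_0$, where $i$ is the inclusion of $\fM_0$. For $\cG\in\bT_0$, the object $i^*i_*\cG$ is a shifted cone of a class in $\Ext^2(\cG,\cG)$. This class is nilpotent, as $\bT_0$ is proper, so $i^*i_*\cG$ generates $\cG$. Hence $\bT\otimes_A\bC=\bT_0$. The categories $\bT\otimes_AA_k$ and $\cD\otimes_AA_k$ thus form two smooth and proper formal deformations of $\bT_0\simeq\cD_0$.

\emph{Step 2: Their periods.}
Trivialize the periodic cyclic homology of both deformations by the Gauss--Manin connection \cite{Get}, and identify the special fibers by $\Theta$. The smallest step of each Hodge filtration is a line. Let $p_\cD(t)$ and $p_\bT(t)$ be the generators whose component in $\HH_{2n}(\cD_0)$ is $\varpi^n$.

The functor $\mathsf E\colon\bT\to\cD$ is defined over $A$. It induces a constant linear map that sends $p_\bT(t)$ to a multiple of $p_\cD(t)$. This map is given by an algebraic cycle, so it preserves every $\HH_j(\cD_0)$. By Proposition \ref{prop:seed}, it is the identity on $\HH_{\rm top}$. Therefore
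\begin{equation}\label{eq:period}
p_\cD(t)\text{ and }p_\bT(t)\text{ have the same component in }\HH_{2n-2}(\cD_0).
\end{equation}

\emph{Step 3: Lifting the kernel.}
Suppose that $\Theta$ lifts over $A_k$. The obstruction to lifting it over $A_{k+1}$ is a class $o\in\Ext^2(\Theta,\Theta)=\HH^2(\cD_0)$. The semiregularity map sends an obstruction class to the failure of the flat extension of the Chern character to remain in the Hodge filtration \cite{Pri}, see also \cite{Per}. For the kernel of $\Theta$, this says that
$$p_\bT(t)-p_\cD(t)\equiv\pm t^{k+1}\,o\cap\varpi^n\pmod{t^{k+2}}.$$
The cap product with $\varpi^n$ is an isomorphism $\HH^2\to\HH_{2n-2}$. So $o=0$ by \eqref{eq:period}, and $\Theta$ lifts to all orders. Grothendieck existence for stacks with proper good moduli spaces \cite[Sec.\ 4]{HLP} now gives a kernel over $A$, and hence a functor $\Theta\colon\cD\to D^b(\fM)$.

\emph{Step 4: The generic fiber.}
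The charts at closed points cover $\fM$. By semicontinuity of the weights, $\Theta_K$ takes values in $\bT_{-n}(\fM_K)$. All Ext-groups are finite $A$-modules, so $\Theta$ is fully faithful by Nakayama's lemma. Applied to the cone of the counit, the same lemma shows that every object restricting to $\bT_0$ lies in the image of $\Theta$.

Let $\cG\in\bT_{-n}(\fM_K)$ be non-zero and let $y\in M_K$ be a closed point of its support. After a finite extension of $A$, the point $y$ extends to a section of $M$, which lifts to a chart. Tensor the generator $\cT$ of this chart with the Koszul complex on equations of the section. The result is supported over the section, so it defines an object of $D^b(\fM)$. It lies in the image of $\Theta$, and its fiber over $K$ has a non-zero map to a shift of $\cG$. So the admissible image of $\Theta_K$ has zero orthogonal.
\end{proof}

\begin{theorem}\label{thm:cubic}
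In both cases of Theorem \ref{thm:A}, we have $\bT_{-n}(\fM_\sigma(\cA_Y,v))\simeq\cA_Y^{[n]}$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:PT}(iv), we are free to change $\sigma$.

(i) Let $u\in v^\perp$ be primitive, algebraic and isotropic. By \cite[Prop.\ 33.1]{BLM} and its proof, a moduli space of stable objects of class $u$ is a K3 surface $S$. Its universal object gives an equivalence $\cA_Y\simeq D^b(S,\beta)$ that sends $u$ to the class of a point. Since skyscraper sheaves are stable by construction, the distinguished components of the stability manifolds correspond.

The lattice $\Pic(S)$ is the algebraic part of $u^\perp/u$ and has rank one. After a shift, $v$ is the Mukai vector of twisted sheaves with support in some $|eH|$. Take $\sigma$ in the Gieseker chamber and apply Proposition \ref{prop:seed}.

(ii) Put $\Lambda=\wt H^{1,1}(\cA_Y,\bZ)$, which has rank two or three. Choose $x\in\Lambda\cap v^\perp$ with $x^2\gg0$, primitive if $\rk\Lambda=3$. The lattice $\Lambda^\perp$ contains a unimodular hyperbolic plane. In it, choose a primitive vector $y$ with $y^2=-x^2$. Then $\Lambda'=\Lambda\oplus\bZ y$ is a primitive sublattice, and $u=x+y$ is primitive, isotropic and orthogonal to $v$.

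As $x^2$ grows, the lattices $\Lambda'$ define infinitely many divisors in the period space of $\Lambda$-marked cubics. All but finitely many of them meet the open image of the period map. So $Y$ specializes to a smooth cubic $Y_0$ with algebraic Mukai lattice $\Lambda'$. As in (i), we get $\cA_{Y_0}\simeq D^b(S,\beta)$, with $v$ of rank zero and first Chern class $eH$. If $\rk\Lambda=2$, then $\Pic(S)=\bZ H$.

If $\rk\Lambda=3$, then $\Pic(S)$ has rank two. The divisibility of $u$ in $\Lambda'$ divides $\det\Lambda$, so
$$|\det\Pic(S)|=\frac{|\det\Lambda|\,x^2}{\operatorname{div}(u)^2}$$
is as large as we like. After spherical twists along $(-2)$-curves, we may assume that $H$ is nef. We have $H^2\le2n-2$. By adjunction and the Hodge index theorem, an integral curve of bounded degree spans together with $H$ a lattice of bounded determinant. Its class is therefore a multiple of $H$. So $H$ is ample and Remark \ref{rem:general} applies.

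Join $Y_0$ to $Y$ by a curve $T$ of $\Lambda$-marked cubics. After shrinking $T$ and passing to a finite cover, there is a relative stability condition that lies in the Gieseker chamber at $Y_0$ and is $v$-generic at very general points. This follows from \cite[Rems.\ 30.6, 30.7, Prop.\ 30.8]{BLM}, as in the proof of \cite[Prop.\ 7.3]{HS}. Proposition \ref{prop:deform} gives the equivalence for a very general member of $T$. This member and $Y$ are both generic points of the space of $\Lambda$-marked cubics over a countable field of definition. They differ by an automorphism of $\bC$, which transports the equivalence to $Y$.
\end{proof}

The smallest non-primitive example is $v=2\lambda_1+2\lambda_2$, where $\lambda_1,\lambda_2$ are the standard generators of $A_2\subset\wt H^{1,1}(\cA_Y,\bZ)$. Here the moduli space has a symplectic resolution of O'Grady's ten-dimensional type \cite{LPZ}.

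\begin{corollary}
Let $Y$ be a very general cubic fourfold, let $\sigma$ be generic and let $w$ be odd. Then
$$\bT_w(\fM_\sigma(\cA_Y,2\lambda_1+2\lambda_2))\simeq\cA_Y^{[5]}.$$
\end{corollary}
\begin{proof}
We have $v^2=8$, so the case $w=-5$ is Theorem \ref{thm:cubic}. Since $\langle\lambda_1,v\rangle=2$, tensoring with the determinant line bundle of $\lambda_1$ changes the weight by two.
\end{proof}

\begin{thebibliography}{MSYZ25}
\bibitem[AT14]{AT} N.~Addington, R.~Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math.\ J.\ 163 (2014).
\bibitem[Ari13]{Ari} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J.\ Algebraic Geom.\ 22 (2013).
\bibitem[AG60]{AG} M.~Auslander, O.~Goldman, \emph{Maximal orders}, Trans.\ Amer.\ Math.\ Soc.\ 97 (1960).
\bibitem[BS94]{BS} S.~Bando, Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and analysis on complex manifolds, 1994.
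\bibitem[BL+21]{BLM} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry, P.~Stellari, \emph{Stability conditions in families}, Publ.\ Math.\ IH\'ES 133 (2021).
\bibitem[BH25]{BH} A.~Bottini, D.~Huybrechts, \emph{Derived categories of Fano varieties of lines}, preprint, 2025.
\bibitem[BKR01]{BKR} T.~Bridgeland, A.~King, M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J.\ Amer.\ Math.\ Soc.\ 14 (2001).
\bibitem[BM02]{BM} T.~Bridgeland, A.~Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J.\ Algebraic Geom.\ 11 (2002).
\bibitem[BF03]{BF} R.-O.~Buchweitz, H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compos.\ Math.\ 137 (2003).
\bibitem[Dav24]{Dav} B.~Davison, \emph{Purity and 2-Calabi--Yau categories}, Invent.\ Math.\ 238 (2024).
\bibitem[DS17]{DS} T.~Dedieu, E.~Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ.\ Mat.\ 61 (2017).
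\bibitem[Get93]{Get} E.~Getzler, \emph{Cartan homotopy formulas and the Gauss--Manin connection in cyclic homology}, Israel Math.\ Conf.\ Proc.\ 7 (1993).
\bibitem[Hai01]{Hai} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J.\ Amer.\ Math.\ Soc.\ 14 (2001).
\bibitem[HL20]{HL} D.~Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.
\bibitem[HLP23]{HLP} D.~Halpern-Leistner, A.~Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos.\ Math.\ 159 (2023).
\bibitem[HS26]{HS} M.~Hartlieb, S.~Shah, \emph{Twisted Arinkin transforms and derived categories of moduli spaces on Kuznetsov components}, arXiv:2603.11350.
\bibitem[HMS09]{HMS} D.~Huybrechts, E.~Macr\`i, P.~Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math.\ J.\ 149 (2009).
\bibitem[KLS06]{KLS} D.~Kaledin, M.~Lehn, C.~Sorger, \emph{Singular symplectic moduli spaces}, Invent.\ Math.\ 164 (2006).
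\bibitem[KS25]{KS} K.~Kemboi, E.~Segal, \emph{The Fano of lines, the Kuznetsov component, and a flop}, preprint, 2025.
\bibitem[Li]{Li} M.~Li, \emph{Construction of Poincar\'e sheaf on stack of rank 2 Higgs bundles}, Adv.\ Math.
\bibitem[LPZ22]{LPZ} C.~Li, L.~Pertusi, X.~Zhao, \emph{Elliptic quintics on cubic fourfolds, O'Grady 10, and Lagrangian fibrations}, Adv.\ Math.\ 408 (2022).
\bibitem[Lun10]{Lun} V.~Lunts, \emph{Formality of DG algebras (after Kaledin)}, J.\ Algebra 323 (2010).
\bibitem[Mar24]{Mar} E.~Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of K3$^{[n]}$ type are algebraic}, Compos.\ Math.\ 160 (2024).
\bibitem[Mat]{Mat} D.~Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math.\ Res.\ Lett.\ 7 (2000); \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer.\ J.\ Math.\ 127 (2005).
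\bibitem[MSYZ25]{MSYZ} D.~Maulik, J.~Shen, Q.~Yin, R.~Zhang, \emph{The $D$-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2408.14775.
\bibitem[MRV19]{MRV} M.~Melo, A.~Rapagnetta, F.~Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians, II}, Geom.\ Topol.\ 23 (2019).
\bibitem[PT23a]{PT1} T.~P\u adurariu, Y.~Toda, \emph{Quasi-BPS categories for symmetric quivers with potential}, arXiv:2309.08425.
\bibitem[PT23b]{PT2} T.~P\u adurariu, Y.~Toda, \emph{Quasi-BPS categories for K3 surfaces}, arXiv:2309.08437.
\bibitem[Per26]{Per} A.~Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, arXiv:2604.00511.
\bibitem[Pri24]{Pri} J.~Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math.\ Sigma 12 (2024).
\bibitem[SV14]{SV} A.~Soldatenkov, M.~Verbitsky, \emph{$k$-symplectic structures and absolutely trianalytic subvarieties in hyperk\"ahler manifolds}, arXiv:1409.1100.
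\bibitem[Tod26a]{To1} Y.~Toda, \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}, arXiv:2602.09359.
\bibitem[Tod26b]{To2} Y.~Toda, \emph{The Dolbeault geometric Langlands-type conjecture for smooth surfaces}, arXiv:2611.33778.
\bibitem[Ver98]{Ve1} M.~Verbitsky, \emph{Trianalytic subvarieties of the Hilbert scheme of points on a K3 surface}, Geom.\ Funct.\ Anal.\ 8 (1998).
\bibitem[Ver99]{Ve2} M.~Verbitsky, \emph{Hyperholomorphic sheaves and new examples of hyperk\"ahler manifolds}, in: D.~Kaledin, M.~Verbitsky, Hyperk\"ahler manifolds, International Press, 1999.
\bibitem[Zha25]{Zha} R.~Zhang, \emph{A twisted derived category of hyper-K\"ahler varieties of K3$^{[n]}$-type}, arXiv:2502.02143.
\end{thebibliography}
\end{document}
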